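\documentclass[leqno,11pt,a4paper]{article}
\usepackage[left=3cm,right=3cm,top=2.4cm,bottom=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[british]{babel}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tM}{\widetilde{\mathcal{M}}}
\newcommand{\tm}{\tilde m}
\newcommand{\be}{\mathbf{e}}
\newcommand{\sgn}{\operatorname{sgn}}
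\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dint}{{\rm d}}

\begin{document}

\title{\bfseries Viscosity and transverse diffusion of entangled Poisson rods}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A liquid of infinitely thin Brownian rods in three dimensions is considered, in which all rods move and no two of them can cross. Its equilibrium is a Poisson segment process of density $n$. Doi and Edwards predicted in 1978 that the zero-shear viscosity of this liquid grows like $n^3$. This cubic law is proven, with upper and lower bounds that agree up to a constant factor and are uniform in the volume. It is also shown that the transverse self-diffusion coefficient has the exact order $n^{-2}$, as predicted by Teraoka and Hayakawa and by Szamel. The slowing down is deduced from a static reconstruction theorem: a blurred picture of the rods, together with the information which rod passes over which, determines their lines with precision $1/n$, and the errors in the total stress add up as if they were independent.
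\end{abstract}

\section{Introduction}

Solutions of long, thin and rigid rods are the simplest systems in which entanglement can be studied; see \cite[Chapters 8 and 9]{DEbook}. Rods of zero thickness exclude no volume, so that in equilibrium they form an isotropic Poisson segment process. All that remains of their interaction is that they cannot pass through each other. Doi \cite{Doi} and Doi and Edwards \cite{DE} argued that, for rods of unit length at a large density $n$, each rod is confined to a tube of width $1/n$, which it can leave only by sliding along its axis. This led them to the \textbf{cubic law}, according to which the viscosity has order $n^3$. Their argument treats the neighbours of a rod as fixed obstacles and the stress as a sum of independent contributions. Fixman \cite{Fixman} disputed it and proposed a slowing down by a factor $n$ instead of $n^2$, which would make the viscosity quadratic. A second prediction, obtained from mean-field approximations by Teraoka and Hayakawa \cite{TH} and Szamel \cite{Szamel}, is that diffusion perpendicular to the axis is reduced by a factor of order $n^{-2}$. Simulations support the tube picture \cite{LHF16,LHF17}; for further theory and for experiments we refer to \cite{Lang,SS}. The rigorous derivations of the rheology of Brownian suspensions in \cite{Duerinckx,HLM} concern hydrodynamic effects in regimes without entanglement, and we know of no published proof of either prediction.

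We prove both laws for the full many-body dynamics, without logarithmic losses and uniformly in the size of the system. The main difficulty is that the stress is a collective quantity. An estimate for a single rod does not control it, because the rods of a large region could move coherently. Such motions exist, since an affine deformation of space creates no crossings at all.

Our approach converts the dynamical question into a statistical one. Any quantity that can be estimated accurately from blurred positions and crossing signs has to relax slowly. To construct the estimators we use a Poisson U-statistic of order two over pairs of nearby lines, with a kernel chosen so that its first-order projection is prescribed; see \cite{RS} for such statistics in general and \cite{Schneider,ST} for pairs of flats. We combine it with three familiar devices of statistical inference, namely posterior replicas, the leave-one-out or cavity method (see \cite{ZK} for both) and the median of independent estimators \cite{NY}.

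Section \ref{sec:results} contains the model and the results, and Section \ref{sec:background} the necessary integral geometry. In Section \ref{sec:dynamics} the two laws are derived from the reconstruction theorem, whose proof occupies Sections \ref{sec:linear} and \ref{sec:reconstruction}.

\section{Statement of the main results}\label{sec:results}

\subsection{Framework}

A \textbf{rod} is a pair $z=(x,u)$ with $x$ in the torus $\RR^3/\Lambda\ZZ^3$ and $u$ in the unit sphere. It occupies the segment $\{x+su:|s|\leq 1/2\}$. We write $\dint u$ for the uniform probability measure on the sphere and $P_u$ for the orthogonal projection onto $u^\perp$. Let $Z=\{z_i\}$ be a Poisson process of rods with intensity measure $n\,\dint x\,\dint u$.

Fix the bare diffusion coefficients $D_\parallel,D_\perp,D_{\rm r}>0$ and put
$$\Gamma_i(f)=D_\parallel\,(u_i\cdot\nabla_{x_i}f)^2+D_\perp\,|P_{u_i}\nabla_{x_i}f|^2+D_{\rm r}\,|\nabla_{u_i}f|^2,\qquad \cE(f)=\EE\sum_i\Gamma_i(f)(Z).$$
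Let $\Omega_N$ be the open set, of full measure, of all $N$-tuples of pairwise disjoint rods. The domain of $\cE$ consists of the symmetric functions $f$ that belong to the Sobolev space $H^1(\Omega_N)$ for every $N$ and satisfy $\EE f^2+\cE(f)<\infty$. Such a function may jump when one rod passes through another. The semigroup $(\mathsf P_t)_{t\geq0}$ of this Dirichlet form describes Brownian rods which are reflected upon contact, and we call it the \textbf{rod liquid}. We assume throughout that
\begin{description}
\item[\textbf{(A)}] $n\geq n_0$ and $\Lambda\geq n$,
\end{description}
where $n_0$ is a large constant. The letters $c$ and $C$ denote positive constants which may change from line to line and never depend on $n$ or $\Lambda$. In particular, all bounds persist in the thermodynamic limit $\Lambda\to\infty$. The $L^p$-norm of a random variable is written $\|\cdot\|_p$.

\subsection{The viscosity}

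In units of the thermal energy, the elastic shear stress of the rods is $3\Lambda^{-3}S$, where
$$S=\sum_i\tau(u_i),\qquad \tau(u)=u^{(1)}u^{(2)}$$
and $u^{(k)}$ is the $k$-th coordinate of $u$; cf.\ \cite{DEbook}. The \textbf{stress relaxation modulus} and the \textbf{zero-shear viscosity} are defined by the Green--Kubo formulas
$$G(t)=9\Lambda^{-3}\,\EE[S\,\mathsf P_tS]\qquad\text{and}\qquad \eta=\int_0^\infty G(t)\,\dint t.$$
The function $G$ is non-negative and non-increasing, and $G(0)=3n/5$.

\begin{theorem}\label{thm:viscosity}
The viscosity satisfies
$$c\,n^3\leq\eta\leq C\,n^3.$$
Moreover, for all $t>0$,
$$\frac{3n}{5}\Big(1-C\,\frac{1+t}{n^2}\Big)\leq G(t)\leq \frac{C\,n^3}{t}.$$
\end{theorem}

Thus, asymptotically, none of the stress relaxes at times $t\ll n^2$, and all of it has relaxed at times $t\gg n^2$.

\begin{remark}
The solvent and the instantaneous viscous stress of the rods contribute further terms of order at most $n$ to the measured viscosity, which do not affect the cubic law. As in \cite{LHF16,LHF17,Szamel}, the model contains neither thickness nor hydrodynamic interactions. We determine the order of $\eta$ and do not show that $\eta/n^3$ converges.
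\end{remark}

\subsection{Transverse diffusion}

Add to $Z$ an independent, uniformly distributed \textbf{tagged rod} $z_0$, and let $\cE^0(f)=\EE\sum_{i\geq0}\Gamma_i(f)$ be the corresponding form on functions $f(z_0,Z)$. For a unit vector $\be$, the \textbf{self-diffusion coefficient} in direction $\be$ is defined by the usual variational formula
$$D_{\rm self}=\inf_f\,\cE^0(\be\cdot x_0+f);$$
see \cite{KV,Osada}. Here $f$ runs through the domain of $\cE^0$, and only the gradient $\be$ of the multivalued function $\be\cdot x_0$ enters. A free rod has $D_{\rm self}=(D_\parallel+2D_\perp)/3$. Accordingly, the \textbf{transverse diffusion coefficient} $D_{\rm tr}$ of the liquid is defined by $D_{\rm self}=(D_\parallel+2D_{\rm tr})/3$.

\begin{theorem}\label{thm:transverse}
The transverse diffusion coefficient satisfies
$$c\,n^{-2}\leq D_{\rm tr}\leq C\,n^{-2}.$$
\end{theorem}

\begin{remark}
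For slender rods in a solvent one has $D_\parallel=2D_\perp$. In this case $D_{\rm self}$ tends to one half of its dilute value as $n\to\infty$.
\end{remark}

\subsection{Reconstruction from crossing signs}

Fix a small absolute constant $a>0$. For each rod $z_i$ we observe, independently, a \textbf{blurred rod} $Y_i=(X_i,U_i)$ with density $q(z_i,\cdot)$. We choose $q(z,Y)$ as a function of $|X-x|$ and $|U-u|$ which vanishes unless both are at most $a$, and such that $\sqrt q$ is smooth.

A pair $(Y,Y')$ is called \textbf{eligible} if $|U\times U'|\geq1/3$ and the closest points $X+sU$ and $X'+s'U'$ of the two axes satisfy $|s|,|s'|\leq 1/3$ and have distance at most $1/3$. On the torus, this refers to the nearest representatives. The sign of
$$\Delta(z,z')=(x-x')\cdot(u\times u')$$
tells on which side two rods pass each other. The \textbf{data} $\cD$ consist of all blurred rods and of the signs $\sgn\Delta(z_i,z_j)$ for all eligible pairs $(Y_i,Y_j)$.

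\begin{theorem}\label{thm:reconstruction}
\begin{itemize}
\item[(i)] In the system with a tagged rod there is a $\cD$-measurable line $\hat\ell$ with direction $\hat u$ such that
$$\|\dist(x_0,\hat\ell)\|_8+\|\hat u-u_0\|_8\leq C/n.$$
\item[(ii)] The conditional variance of the stress satisfies
$$\EE\,\VV(S\,|\,\cD)\leq C\Lambda^3/n.$$
\end{itemize}
\end{theorem}

There are $n\Lambda^3$ rods on average, so that (ii) is the bound that independent errors of size $1/n$ would give.

\section{Background material on crossings and replicas}\label{sec:background}

Our estimators will use only the data in balls of radius $Cn^{1/3}$. By \textbf{(A)} we can therefore work in $\RR^3$ instead of the torus when constructing them. We write $B(y,r)$ for the ball with centre $y$ and radius $r$.

\subsection{Coordinates}

Given $Y=(X,U)$, we describe a nearby line by $\xi=(\alpha,\beta)\in U^\perp\times U^\perp$. We call $m=(Y,\xi)$ a \textbf{mark} and $\omega=(U,\alpha,\beta)$ its \textbf{shape}, and also write $m=(X,\omega)$. The line of $m$ consists of the points
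$$y(m,s)=X+\alpha+sv,\qquad s\in\RR,\qquad\text{where } v=U+\beta,$$
and has direction $u=v/|v|$. Only the convex set of \textbf{admissible} coordinates $|\alpha|,|\beta|\leq4a$ is considered, and $Y$ is identified with the mark $(Y,0)$. An increment $e=(e_\alpha,e_\beta)$ of $\xi$ displaces $y(m,s)$ by $e(s):=e_\alpha+se_\beta$.

The blurred rods together with the lines of the true rods form a Poisson process $\cM=\{m_j\}$ of marks with intensity measure $n\,\dint m$, where $\dint m=\dint X\,\pi(\dint\omega)$. The probability measure $\pi$ is invariant under the orthogonal group, so that $u$ is uniform. Under $\pi$ we have $|\alpha|,|\beta|\leq2a$, and $\xi$ has a bounded density given $U$. The data are a function of $\cM$, because $\Delta(z,z')$ has the same sign as the symmetric expression
$$\Delta(m,m')=(X+\alpha-X'-\alpha')\cdot(v\times v').$$

Let $w:\RR\to[0,1]$ be smooth and even, equal to $1$ on $[-1/5,1/5]$ and supported in $[-1/4,1/4]$. For two non-parallel marks let $y(m,s)$ and $y(m',s')$ be the closest points of their lines, let $d$ be the distance of these points, and put
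$$\nu=\frac{v\times v'}{|v\times v'|},\qquad \Theta(m,m')=w(s)\,w(s')\,w(d)\,w(u\cdot u').$$
With the value zero on parallel pairs, $\Theta$ is smooth and symmetric. By continuity, the following holds if $a$ is small.
\begin{description}
\item[\textbf{(F1)}] If $(Y,Y')$ is eligible and the centres and directions of two rods $z,z'$ are within $2a$ of those of $Y,Y'$, then $\Delta(z,z')=0$ only if the rods intersect.
\item[\textbf{(F2)}] If $\Theta(m,m')\neq0$, then $(Y,Y')$ is eligible.
\item[\textbf{(F3)}] If $(Y,Y')$ is eligible, then $|v\times v'|\geq1/4$ and $d\leq2/5$ for all admissible $\xi,\xi'$.
\end{description}

For fixed $m$ and $\omega'$ we have $X'=X+\alpha+sv-\alpha'-s'v'-\Delta\,\nu/|v\times v'|$, and hence $\dint X'=\dint s\,\dint s'\,\dint\Delta$. This is the change of variables behind the proximity formulas in \cite{Schneider} and \cite[Lemma 4.1]{ST}. It has two consequences. Firstly,
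\begin{equation}\label{eq:slab}
\int{\bf 1}\{(Y,Y')\text{ eligible},\ |\Delta(m,m')|\leq t\}\,\dint m'\leq Ct.
\end{equation}
Secondly, let $Y$ be fixed and let $\varphi(m')$ be a $C^2$-function which vanishes unless $(Y,Y')$ is eligible. Then $\Phi(\xi)=\int\varphi(m')\sgn\Delta((Y,\xi),m')\,\dint m'$ has $C^2$-norm at most $C\|\varphi\|_{C^2}$, and
\begin{equation}\label{eq:crossing}
\nabla\Phi(\xi)\,e=2\iiint\varphi(m')\;e(s)\cdot(v\times v')\,\dint s\,\dint s'\,\pi(\dint\omega').
\end{equation}
Here $m=(Y,\xi)$, and $m'$ is the mark of shape $\omega'$ with $y(m',s')=y(m,s)$. Indeed, the derivative of the sign is twice the Dirac measure at $\Delta=0$, and there the derivative of $\Delta$ in direction $e$ equals $e(s)\cdot(v\times v')$.

\subsection{Replicas and norms}

For a ball $\BB$, let $\cD_\BB$ be the data of the marks with $X_j\in\BB$. An \textbf{estimator} based on $\BB$ is a function of $\cD_\BB$ and of independent auxiliary randomness. A \textbf{replica} $\tM=\{\tm_j\}$ in $\BB$ is a conditionally independent copy of these marks given $\cD_\BB$. It is again a Poisson process, it has the same blurred rods, and it can be sampled from the data. We put $e_j=\xi_j-\tilde\xi_j$. Since $\cM$ and $\tM$ have the same joint distribution with any estimator $\hat T$ based on $\BB$, every functional $T$ of the marks in $\BB$ satisfies
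\begin{equation}\label{eq:replica}
\|T(\cM)-T(\tM)\|_2\leq2\,\|T(\cM)-\hat T\|_2.
\end{equation}
For quantities $g_j$ attached to the marks and a set $Q$ of diameter at most $10$ we write
$$[g]_{p,Q}=\Big(\frac1n\,\EE\sum_{X_j\in Q}|g_j|^p\Big)^{1/p}.$$
Suppose that $\hat\xi_0$ is an estimator, based on $\BB$, for the coordinates of a mark $m_0$ added to $\cM$. Applying it to each mark in turn and using the Mecke formula \cite[Theorem 4.1]{LP}, we obtain in the same way
\begin{equation}\label{eq:mecke}
[e]_{p,Q}^p\leq2^p\int_{X_0\in Q}\EE|\hat\xi_0-\xi_0|^p\,\dint m_0,\qquad Q\subset\BB.
\end{equation}
H\"older's inequality and the moment bounds for the number of marks in $Q$ give
\begin{equation}\label{eq:holder}
\Big\|\frac1n\sum_{X_j\in Q}|g_j|\Big\|_2\leq C_p\,[g]_{p,Q},\qquad p>2.
\end{equation}
Finally, let $g$ be a function of a point of $\RR^3$ and possibly of further variables. Restrict the point to a cube of the unit grid and take the $C^r$-norm in all variables. We denote by $|g|_{r,p}$ the $\ell^p$-norm of the resulting sequence, indexed by the cubes.

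\section{Proof of Theorems \ref{thm:viscosity} and \ref{thm:transverse}}\label{sec:dynamics}

In this section Theorem \ref{thm:reconstruction} is taken for granted. We write $\nabla_i$ for the gradient in $z_i$.

\subsection{Two preparatory lemmas}

The first lemma is a version of the Cram\'er--Rao inequality. It turns estimators into functions of small energy.

\begin{lemma}\label{lem:test}
Fix the number $N$ of rods. Let $T(Z,\cD)$ be bounded and measurable and, for fixed $\cD$, continuously differentiable in $Z$ with uniformly bounded gradient. Then $f(Z)=\EE[T\,|\,Z]$ belongs to $H^1(\Omega_N)$ and
$$\sum_i\big|\nabla_if-\EE[\nabla_iT\,|\,Z]\big|^2\leq C\,\VV(T\,|\,Z),$$
where $C$ does not depend on $N$.
\end{lemma}

\paragraph{Proof:} Consider a connected open subset of $\Omega_N$ on which each rod varies by less than $a$. Suppose that $(Y_i)$ has positive density for some configuration in this set. By \textbf{(F1)}, the signs of all eligible pairs are then constant on the set. We may thus differentiate the integral of $T$ against $\prod_iq(z_i,Y_i)$ with the signs held fixed, which gives
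$$\nabla_if-\EE[\nabla_iT\,|\,Z]=\EE[T\,\nabla_i\log q(z_i,Y_i)\,|\,Z].$$
Given $Z$, the vectors $\nabla_i\log q(z_i,Y_i)$ are independent and centred. Their second moments are bounded because $\sqrt q$ is smooth. Bessel's inequality yields the claim. \hfill$\Box$\\

The second lemma shows that a rod can cover a transverse distance $1/n$ at bounded cost. Let $\cE^\perp(f)$ be defined as $\cE^0(f)$, but with $\nabla_{x_0}f+P_{u_0}\be$ in place of $\nabla_{x_0}f$. Let $R_t$ be the rotation by the angle $t$ about the third coordinate axis.

\begin{lemma}\label{lem:flow}
For $f$ in the domain of $\cE^0$ and $0\leq t_0\leq1/n$ we have
\begin{align}
\EE\big|f((x_0,R_{t_0}u_0),Z)-f(z_0,Z)\big|&\leq C\,(\EE\,\Gamma_0(f))^{1/2},\label{eq:flowrot}\\
\EE\big|f((x_0+t_0P_{u_0}\be,u_0),Z)-f(z_0,Z)+t_0|P_{u_0}\be|^2\big|&\leq C\,\cE^\perp(f)^{1/2}.\label{eq:flowtr}
\end{align}
\end{lemma}

\paragraph{Proof:} By density we may assume that $f$ is smooth on each $\Omega_N$. For $0\leq t\leq t_0$ and $0\leq s\leq6$ put
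$$z_{t,s}=(x_0+sR_tu_0,R_tu_0),\qquad H(t,s)=f(z_{t,s},Z)$$
in the first case, and
$$z_{t,s}=(x_0+tP_{u_0}\be+su_0,u_0),\qquad H(t,s)=f(z_{t,s},Z)+t|P_{u_0}\be|^2$$
in the second. Each $z_{t,s}$ is uniformly distributed and independent of $Z$. Hence $\|\nabla H(t,s)\|_2\leq C\gamma$, where $\gamma$ is the square root on the right-hand side of \eqref{eq:flowrot} or \eqref{eq:flowtr}, respectively. For fixed $t$, the rods $z_{t,s}$ sweep out only a segment, which almost surely meets no rod of $Z$.

Call an interval $I\subset[0,t_0]$ good if there is an $s\in\{0,3,6\}$ such that no $z_{t,s}$ with $t\in I$ meets a rod of $Z$. For each $s$, the mean number of rods meeting one of these $z_{t,s}$ is at most $Cn|I|$. The three swept sets have mutual distance greater than one, so that the three events are independent given $z_0$. A dyadic interval of length $2^{-l}t_0$ is therefore bad with probability at most $C8^{-l}$. In particular, the maximal good dyadic intervals almost surely form a finite partition of $[0,t_0]$.

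If $I=[t,t']$ is good, we can slide from $(t,0)$ to $(t,s)$, move to $(t',s)$ and slide back without any contact. So $|H(t',0)-H(t,0)|$ is at most
$$\int_0^6\big(|\nabla H(t,s)|+|\nabla H(t',s)|\big)\,\dint s+\sum_{s\in\{0,3,6\}}\int_I|\nabla H(r,s)|\,\dint r,$$
and this has $L^2$-norm at most $C\gamma$. A maximal good interval of level $l\geq1$ has a bad parent. The Cauchy--Schwarz inequality now gives
$$\EE|H(t_0,0)-H(0,0)|\leq C\gamma\sum_{l\geq0}2^l\,8^{-l/2}\leq C\gamma,$$
as required. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:viscosity}}

Apply Lemma \ref{lem:test} to $T=\EE[S\,|\,\cD]$. By Theorem \ref{thm:reconstruction} (ii), both $\|S-f\|_2^2$ and $\cE(f)$ are at most $C\,\EE(T-S)^2\leq C\Lambda^3/n$. The spectral theorem gives
$$\EE[S\,(1-\mathsf P_t)S]\leq2\|S-f\|_2^2+2t\,\cE(f)\leq C(1+t)\Lambda^3/n.$$
This is the lower bound for $G(t)$. Integration over $0\leq t\leq cn^2$ shows that $\eta\geq cn^3$.

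For the converse, let $f$ be any function in the domain of $\cE$. We have $\tau(R_{\pi/2}u)=-\tau(u)$, and $R_{\pi/2}$ is a product of at most $2n$ rotations by angles not exceeding $1/n$. Thus \eqref{eq:flowrot} implies
$$|\EE[\tau(u_0)f(Z\cup\{z_0\})]|\leq Cn\,(\EE\,\Gamma_0(f))^{1/2}.$$
By the Mecke formula this says that $|\EE[Sf]|\leq Cn\,(n\Lambda^3)^{1/2}\,\cE(f)^{1/2}$. Consequently,
$$\eta=9\Lambda^{-3}\sup_f\big(2\,\EE[Sf]-\cE(f)\big)\leq Cn^3.$$
Finally, $G(t)\leq\eta/t$ because $G$ is non-increasing. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:transverse}}

Sliding the tagged rod along its axis preserves its distribution and almost surely causes no contact. Hence $\EE[(u_0\cdot\be)\,u_0\cdot\nabla_{x_0}f]=0$ for all $f$ in the domain of $\cE^0$. It follows that $\cE^0(\be\cdot x_0+f)=D_\parallel/3+\cE^\perp(f)$, that is,
$$D_{\rm tr}=\frac32\,\inf_f\cE^\perp(f).$$
For $t_0=1/n$, the expression inside the modulus in \eqref{eq:flowtr} has mean $2/(3n)$. This proves the lower bound.

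For the upper bound, let $\hat x$ be the orthogonal projection of $x_0$ onto the line $\hat\ell$ of Theorem \ref{thm:reconstruction} (i), and apply Lemma \ref{lem:test} to $T=\be\cdot(\hat x-x_0)$. For fixed data we have $\nabla_{x_0}T=-P_{\hat u}\be$, and all other derivatives vanish. Therefore
$$\cE^\perp(f)\leq C\,\EE|P_{u_0}\be-P_{\hat u}\be|^2+C\,\EE T^2\leq Cn^{-2},$$
which completes the proof. \hfill$\Box$

\section{Estimation of linear statistics}\label{sec:linear}

Theorem \ref{thm:reconstruction} is proven by improving the exponent $\theta\in[1/2,1]$ in the following statement.
\begin{description}
\item[\textbf{(H$_\theta$)}] For all large $n$ there is an estimator $\hat\xi_0$ such that, whenever a deterministic mark $m_0$ with $|\alpha_0|,|\beta_0|\leq2a$ is added to $\cM$, it is based on $B(X_0,Cn^{1/3})$ and satisfies $\|\hat\xi_0-\xi_0\|_8\leq Cn^{-\theta}$.
\end{description}
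In this section we assume \textbf{(H$_\theta$)} and put $\varepsilon=n^{-\theta}$. Let $\BB=B(0,Kn^{1/3})$ with a large constant $K$. By \eqref{eq:mecke}, a replica in $\BB$ satisfies
\begin{equation}\label{eq:apriori}
[e]_{8,Q}\leq C\varepsilon\qquad\text{for }Q\subset B(0,7n^{1/3}).
\end{equation}
Our aim is to estimate the \textbf{linear statistics}
$$\Sigma_b(\cM)=\frac1n\sum_jb(m_j)$$
for smooth functions $b$ more accurately than \eqref{eq:apriori} suggests.

\subsection{A preparatory lemma}

A \textbf{force} is a $C^2$-function $f(y,\omega,s)$ with values in $u^\perp$ which has compact support in $y\in\RR^3$ and vanishes for $|s|\geq1/5$. Its \textbf{resultant} is the vector field
$$\bar f(y)=\iint f(y,\omega,s)\,\dint s\,\pi(\dint\omega).$$
We show that every force without resultant is produced by contacts between pairs of rods.

\begin{lemma}\label{lem:kernel}
Let $f$ be a force with $\bar f=0$. Then there is a symmetric kernel $A(m,m')$ which vanishes where $\Theta$ does, satisfies $|A|_{2,p}\leq C|f|_{2,p}$ for $p=1,2$, and is such that
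\begin{equation}\label{eq:kernel}
\frac{\dint}{\dint t}\Big|_{t=0}\int A(m,m')\,\sgn\Delta\big((Y,\xi+te),m'\big)\,\dint m'=\int f(y(m,s),\omega,s)\cdot e(s)\,\dint s
\end{equation}
for all $m=(Y,\xi)$ and all $e$.
\end{lemma}

\paragraph{Proof:} Consider the Hilbert space of functions $g(\omega,s)\in u^\perp$ which are square integrable for $\lambda=\pi(\dint\omega)\,w(s)\,\dint s$, and on it the operator
$$(\cT g)(\omega,s)=\int w(u\cdot u')\,\nu\,\big(\nu\cdot g(\omega',s')\big)\,\lambda(\dint\omega',\dint s').$$
It is self-adjoint and compact, and $\cT g$ is a smooth function of $u$ alone. By isotropy, $\int w(u\cdot u')\,\nu\nu^T\,\lambda(\dint\omega',\dint s')=c_0P_u$ with $c_0>0$. Hence
$$\langle g,(c_0-\cT)g\rangle=\frac12\iint w(u\cdot u')\,\big(\nu\cdot(g(\omega,s)-g(\omega',s'))\big)^2\,\dint\lambda\,\dint\lambda.$$

Let $g$ lie in the null space of $c_0-\cT$. Then $g$ is a smooth function of $u$, and $\nu\cdot g(u)=\nu\cdot g(u')$ whenever $|u\cdot u'|\leq1/5$. Any two points of a great circle are joined by a chain of such pairs on that circle. So for each vector $k\in\RR^3$ the number $k\cdot g(u)$ is the same for all $u\perp k$. As a function of $k$ it is linear on every plane through the origin, and hence linear. Thus $g(u)=P_uV$ for some $V\in\RR^3$.

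The assumption $\bar f=0$ shows that $f(y,\cdot,\cdot)$ is orthogonal to all these functions. By the Fredholm alternative, the equation $(c_0-\cT)g=f$ has a solution $g(y,\omega,s)$, obtained by applying a fixed bounded operator for each $y$. The formula $g=(f+\cT g)/c_0$ defines it for all admissible shapes and shows that $|g|_{2,p}\leq C|f|_{2,p}$. We set
$$A(m,m')=\Theta(m,m')\,\frac{\nu\cdot\big(g(y,\omega,s)-g(y,\omega',s')\big)}{2\,|v\times v'|},$$
where $y$ is the midpoint of the two closest points. This kernel is symmetric and obeys the asserted bounds. By \eqref{eq:crossing}, the left-hand side of \eqref{eq:kernel} is $\int w(s)\,(c_0g-\cT g)(y(m,s),\omega,s)\cdot e(s)\,\dint s$. Since $w=1$ on the support of $f$, the claim follows. \hfill$\Box$\\

We need three special forces. Fix a smooth even function $w_0$ with support in $(-1/5,1/5)$ and integral one. For $k\in U^\perp$ let $k^\sharp=k-(k\cdot\beta)U$. This vector is orthogonal to $u$ and has the same scalar products as $k$ with the elements of $U^\perp$. For a function $b$ of the mark and vector fields $\rho$ and $F$ on $\RR^3$ we put
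\begin{align*}
f_b(y,\omega,s)&=w_0(s)\,(\nabla_\alpha b(m))^\sharp-w_0'(s)\,(\nabla_\beta b(m))^\sharp,\qquad m=(y-\alpha-sv,\omega),\\
f^0_\rho(y,\omega,s)&=(v\cdot\nabla_y+\partial_s)^2\big(w_0(s)\,|v|^{-2}P_u\rho(y)\big),\\
f^1_F(y,\omega,s)&=\tfrac32\,w_0(s)\,P_uF(y).
\end{align*}
For $f=f_b$, the right-hand side of \eqref{eq:kernel} equals $\nabla_\xi b(m)\cdot e$. For $f=f^0_\rho$ it vanishes, because along the line $f^0_\rho$ is a second derivative in $s$ while $e(s)$ is affine. The resultant of $f^1_F$ is $F$, and that of $f^0_\rho$ is
$$\cL\rho:=\int(u\cdot\nabla)^2P_u\rho\,\dint u=\frac1{15}\big(4\operatorname{div}\nabla\rho-2\,\nabla\operatorname{div}\rho\big).$$
This is a Lam\'e operator. It is elliptic and has a fundamental solution which is smooth outside the origin and homogeneous of degree $-1$.

\subsection{A general bound}

\begin{proposition}\label{prop:linear}
Let $b$, $\rho$ and $F$ be smooth with spatial support in $B(0,5n^{1/3})$, and suppose that $\bar f_b=\cL\rho+F$. Then there is an estimator $\hat\Sigma$ based on $\BB$ such that
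$$\|\hat\Sigma-\Sigma_b(\cM)\|_2\leq C\Big((|b|_{4,2}+|\rho|_{4,2})\,\frac{\varepsilon}{\sqrt n}+(|b|_{4,1}+|\rho|_{4,1})\,\varepsilon^2+|F|_{2,1}\,\varepsilon\Big).$$
\end{proposition}

\paragraph{Proof:} Colour the marks in $\BB$ by fair coins, which gives independent Poisson processes $\cM_1$ and $\cM_2$ of density $n/2$. For each colour draw a replica from the data of that colour alone. The pairs $(\cM_1,\tM_1)$ and $(\cM_2,\tM_2)$ are independent, and both satisfy \eqref{eq:apriori}.

\paragraph{Step 1: Linearization.} For a force $f$ let
$$J(f)=\frac1n\sum_j\int f(y(\tm_j,s),\tilde\omega_j,s)\cdot e_j(s)\,\dint s,$$
where the sum extends over both colours. From now on take $f=f_b-f^0_\rho-f^1_F$, so that $\bar f=0$. We have $J(f^0_\rho)=0$, and $J(f_b)$ is the first-order Taylor approximation of $\Sigma_b(\cM)-\Sigma_b(\tM_1\cup\tM_2)$. Using \eqref{eq:holder} and \eqref{eq:apriori} in each unit cube, we find that
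\begin{equation}\label{eq:taylor}
\|\Sigma_b(\cM)-\Sigma_b(\tM_1\cup\tM_2)-J(f)\|_2\leq C\big(|b|_{2,1}\,\varepsilon^2+|F|_{0,1}\,\varepsilon\big).
\end{equation}
It remains to estimate $J(f)$.

\paragraph{Step 2: Few signs are wrong.} For a mark $m$ and $k\in\{1,2\}$, let $N_k(m)$ be the number of indices $i$ of colour $k$ for which $(Y_i,Y)$ is eligible and $\Delta(m_i,m)$ and $\Delta(\tm_i,m)$ have different signs. We claim that
\begin{equation}\label{eq:flips}
\Big(\EE\int_{X\in Q}N_k(m)^4\,\dint m\Big)^{1/4}\leq Cn\varepsilon
\end{equation}
for every unit cube $Q\subset B(0,6n^{1/3})$. For $t=2,4,8,\ldots$ let $N^{(t)}$ count those indices which also satisfy $t\varepsilon/2<|e_i|\leq t\varepsilon$, and let $N^{(1)}$ count those with $|e_i|\leq\varepsilon$. Every index counted by $N^{(t)}(m)$ has $|\Delta(m_i,m)|\leq Ct\varepsilon$. Consider norms with respect to $\PP\otimes\dint m$ on $\{X\in Q\}$. By \eqref{eq:slab} and \eqref{eq:apriori}, the $L^1$-norm of $N^{(t)}$ is at most $Cnt\varepsilon\cdot t^{-8}$. Moreover, $N^{(t)}(m)$ is bounded by a Poisson variable with mean at most $Cnt\varepsilon$. As $n\varepsilon\geq1$, its $L^{16}$-norm is at most $Cnt\varepsilon$. Interpolation bounds the $L^4$-norm by $Cn\varepsilon\,t^{-3/5}$, and summation over $t$ gives \eqref{eq:flips}.

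\paragraph{Step 3: A U-statistic.} Let $A$ be the kernel of Lemma \ref{lem:kernel} and define
$$O=\frac2{n^2}\sum_{i,j}A(\tm_i,\tm_j)\,\big(\sgn\Delta(m_i,m_j)-\sgn\Delta(\tm_i,\tm_j)\big),$$
where $i$ has colour $1$ and $j$ has colour $2$. By \textbf{(F2)}, $O$ can be computed from the data and the replicas. With
$$h_k(m)=\sum_{i\text{ of colour }k}A(\tm_i,m)\,\big(\sgn\Delta(m_i,m)-\sgn\Delta(\tm_i,m)\big),$$
insertion of $\sgn\Delta(\tm_i,m_j)$ gives the decomposition
\begin{equation}\label{eq:telescope}
O=\frac2{n^2}\sum_{m\in\cM_2}h_1(m)+\frac2{n^2}\sum_{m\in\tM_1}h_2(m)+O',
\end{equation}
where
$$O'=\frac2{n^2}\sum_{i,j}\big(A(\tm_i,\tm_j)-A(\tm_i,m_j)\big)\big(\sgn\Delta(m_i,m_j)-\sgn\Delta(\tm_i,m_j)\big).$$

The terms of $O'$ with $X_j$ in a unit cube $Q$ add up to at most $Cn^{-2}\sum_{X_j\in Q}|e_j|N_1(m_j)$ times the $C^1$-norm of $A$ on $Q$. Since $\cM_2$ is independent of $N_1$, \eqref{eq:flips} gives $[N_1]_{4,Q}\leq Cn\varepsilon$ for the marks of colour $2$. Together with \eqref{eq:apriori} and \eqref{eq:holder} for $p=8/3$, this yields $\|O'\|_2\leq C|A|_{2,1}\,\varepsilon^2$.

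The function $h_1$ is independent of the Poisson process $\cM_2$, and $h_2$ is independent of the Poisson process $\tM_1$. Given $h_k$, the corresponding term of \eqref{eq:telescope} therefore has mean $n^{-1}\int h_k\,\dint m$ and variance $2n^{-3}\int h_k^2\,\dint m$. By \eqref{eq:flips}, the expectation of this variance is at most $C|A|_{2,2}^2\,\varepsilon^2/n$. Finally, expand each summand of $\int h_k\,\dint m$ in $e_i$. By \eqref{eq:kernel}, the linear terms of $n^{-1}\int(h_1+h_2)\,\dint m$ add up to $J(f)$. The remainder has $L^2$-norm at most $C|A|_{2,1}\,\varepsilon^2$, by the $C^2$-bound preceding \eqref{eq:crossing}. Altogether,
$$\|O-J(f)\|_2\leq C\big(|f|_{2,2}\,\varepsilon/\sqrt n+|f|_{2,1}\,\varepsilon^2\big).$$
Since $|f|_{2,p}\leq C(|b|_{4,p}+|\rho|_{4,p}+|F|_{2,1})$, this and \eqref{eq:taylor} show that $\hat\Sigma=\Sigma_b(\tM_1\cup\tM_2)+O$ has the required accuracy. \hfill$\Box$

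\subsection{Local statistics}

For a vector field $V$ put $b_V(m)=\frac32\,V(X)\cdot\alpha$. The resultant of $f_{b_V}$ is
$$(\cK V)(y)=\frac32\iint w_0(s)\,(I-Uv^T)\,V(y-\alpha-sv)\,\dint s\,\pi(\dint\omega).$$
The matrix $I-Uv^T$ has trace $2$, so that its mean is $\frac23I$ by isotropy. The symmetry $\omega\mapsto-\omega$ preserves this matrix and changes the sign of $\alpha+sv$. Taylor's formula therefore gives
\begin{equation}\label{eq:K}
|\nabla^l(\cK V-V)(y)|\leq C\sup_{B(y,1)}|\nabla^{l+2}V|,\qquad l=0,1,2,
\end{equation}
where $\nabla^l$ denotes the derivatives of order $l$. From now on we write
$$\theta'=\min\{1,6\theta/5\}.$$

\begin{lemma}\label{lem:local}
Let $b$ be smooth with spatial support in $B(y,2)$ and $\|b\|_{C^5}\leq1$. Then $\Sigma_b(\cM)$ has an estimator based on $B(y,Cn^{1/3})$ whose $L^2$-error is at most $Cn^{-\theta'}$.
\end{lemma}

\paragraph{Proof:} Assume that the centre of the ball is the origin and put $R=n^{\theta'/3}$. Let $\rho$ be the convolution of $\bar f_b$ with the fundamental solution of $\cL$, multiplied by $w(|\cdot|/R)$. Its derivatives up to order four at a point $x$ are bounded by $C(1+|x|)^{-1}$, whence $|\rho|_{4,2}\leq C\sqrt R$ and $|\rho|_{4,1}\leq CR^2$. The field $V=\cL\rho-\bar f_b$ is supported in $\{R/5\leq|x|\leq R/4\}$ and satisfies $|\nabla^lV|\leq CR^{-3-l}$ for $l\leq4$.

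The force of $b+b_V$ has resultant $\cL\rho+F$ with $F=\cK V-V$, and $|F|_{2,1}\leq CR^{-2}$ by \eqref{eq:K}. We use the estimator of $\Sigma_{b+b_V}$ from Proposition \ref{prop:linear} as an estimator of $\Sigma_b$. The Poisson sum $\Sigma_{b_V}$ is centred and has variance at most $C/(nR^3)$. So the total error is at most
$$C\big(R^{1/2}n^{-1/2}\varepsilon+R^2\varepsilon^2+R^{-2}\varepsilon+n^{-1/2}R^{-3/2}\big).$$
The four terms are negative powers of $n$ with exponents $\theta+\frac12-\frac{\theta'}6$, $2\theta-\frac{2\theta'}3$, $\theta+\frac{2\theta'}3$ and $\frac{1+\theta'}2$. Each of them is at least $\theta'$. \hfill$\Box$

\section{Proof of Theorem \ref{thm:reconstruction}}\label{sec:reconstruction}

\subsection{Signed crossing counts}

Fix a blurred rod $Y_0$. We define the weight $\varphi(Y)=\Theta(Y_0,Y)\,(\nu,s\nu)\in U_0^\perp\times U_0^\perp$, where $\nu$ and $s$ belong to the pair of axes $(Y_0,Y)$, and the signed count
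$$W(\xi,\cM)=\sum_j\varphi(Y_j)\,\sgn\Delta\big((Y_0,\xi),m_j\big).$$
If the mark $m_0=(Y_0,\xi_0)$ is added to $\cM$, then $W(\xi_0,\cM)$ is known from the data by \textbf{(F2)}. Write $\EE W(\xi,\cM)=n\Phi(\xi)$. By \eqref{eq:crossing}, the quadratic form $e\cdot\nabla\Phi(\xi)e$ converges as $a\to0$, uniformly in $\xi$, to
$$2\iiint w(s)\,w(s')\,w(U_0\cdot U')\,|U_0\times U'|\,(\nu\cdot e(s))^2\,\dint s\,\dint s'\,\dint U',$$
which is positive definite. We take $a$ so small that $e\cdot\nabla\Phi(\xi)e\geq c|e|^2$. This is the last condition on $a$, and it implies
\begin{equation}\label{eq:injective}
|\Phi(\xi)-\Phi(\xi_0)|\geq c\,|\xi-\xi_0|\qquad\text{for all admissible }\xi,\xi_0.
\end{equation}

\begin{lemma}\label{lem:coercive}
For every admissible $\xi_0$ there is a random variable $\Xi$ with $\EE\,\Xi^2\leq C$ such that, for all admissible $\xi$,
$$n\,|\xi-\xi_0|\leq C\,|W(\xi,\cM)-W(\xi_0,\cM)|+\Xi.$$
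\end{lemma}

\paragraph{Proof:} Let $\gamma>0$ be a small constant. For $t=1,2,4,\ldots$ cover the admissible part of the shell $\{t\leq n|\xi-\xi_0|\leq2t\}$ by a bounded number of balls of radius $\gamma t/n$ with centres $\xi_l$ in it. The difference $W(\xi_l,\cM)-W(\xi_0,\cM)$ is a Poisson sum of bounded terms. By \eqref{eq:slab} the mean number of non-zero terms is at most $Ct$, and by \eqref{eq:injective} the mean of the sum has norm at least $ct$. Again by \eqref{eq:slab}, the oscillation of $W$ on the ball around $\xi_l$ is at most $C$ times a Poisson variable with mean at most $C\gamma t$. For small $\gamma$, Bernstein's inequality shows that $|W(\xi,\cM)-W(\xi_0,\cM)|\geq ct/2$ on the whole shell, except with probability $Ce^{-ct}$. Let $\Xi$ be twice the largest $t$ for which this fails, and $\Xi=1$ if there is none. \hfill$\Box$\\

The next lemma says that only the smooth part of the errors of the neighbours is passed on to a further rod.

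\begin{lemma}\label{lem:contraction}
Let $\tM$ be a replica in a ball containing $Q=B(X_0,2)$, let $|\beta_0|\leq4a$ and let $0<h<1$. Then
\begin{equation*}
\begin{split}
\frac1{n^2}\,\EE\int_{|\alpha|\leq4a}&\big|W((\alpha,\beta_0),\cM)-W((\alpha,\beta_0),\tM)\big|^2\,\dint\alpha\\
&\leq C\Big(\frac{[e]_{2,Q}}n+h\,[e]_{2,Q}^2+[e]_{3,Q}^3\Big)+C_h\sup_b\|\Sigma_b(\cM)-\Sigma_b(\tM)\|_2^2.
\end{split}
\end{equation*}
Here $C$ does not depend on $h$, and $b$ ranges over the smooth functions with spatial support in $Q$ and $\|b\|_{C^5}\leq1$.
\end{lemma}

\paragraph{Proof:} We consider only marks $m$ for which $(Y_0,Y)$ is eligible, and identify $U_0^\perp$ with $\RR^2$.

\paragraph{Step 1: Reduction to half-planes.} The function $\alpha\mapsto\Delta((Y_0,\alpha,\beta_0),m)$ is affine, with gradient $P_{U_0}(v_0\times v)$. It is thus positive on a half-plane $\{\alpha\cdot\zeta_\vartheta>\varrho\}$, where $\zeta_\vartheta=(\cos\vartheta,\sin\vartheta)$. By \textbf{(F3)} we have $|\varrho|\leq1$, and $L(m)=(\vartheta,\varrho)$ is a smooth function of $m$ with values in $\TT^2=(\RR/2\pi\ZZ)^2$. The image of $\dint m$ under $L$ has a bounded density. Indeed, $\vartheta$ is a function of the direction of $v_0\times u$, which is uniform on a circle, and for fixed $\omega$ the number $\varrho$ is affine in $X$ with a gradient of length at least one.

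Put $L_j=L(m_j)$, $\tilde L_j=L(\tm_j)$ and $\mu=\sum_j\varphi(Y_j)(\delta_{L_j}-\delta_{\tilde L_j})$. The difference of the two counts is $2\int{\bf 1}\{\alpha\cdot\zeta_\vartheta>\varrho\}\,\dint\mu$. We claim that its squared $L^2$-norm on the unit disc is at most
\begin{equation}\label{eq:sobolev}
C\sum_{k\in\ZZ^2}(1+|k|^2)^{-3/2}\,|\hat\mu(k)|^2.
\end{equation}
By duality it suffices to show, for $g\in L^2$ supported in the disc, that the function
$$(\vartheta,\varrho)\mapsto w(\varrho/5)\int g(\alpha)\,{\bf 1}\{\alpha\cdot\zeta_\vartheta>\varrho\}\,\dint\alpha$$
has $H^{3/2}$-norm at most $C\|g\|_{L^2}$. The first derivatives of the integral are combinations, with smooth coefficients, of the Radon transforms of $g$, $\alpha^{(1)}g$ and $\alpha^{(2)}g$. So the claim follows from the classical fact that the Radon transform of such a function has $H^{1/2}$-norm at most $C\|g\|_{L^2}$ in $(\vartheta,\varrho)$; see \cite[Section II.5]{Natterer}. We recall the reason. Its Fourier transform in both variables is the $l$-th Fourier coefficient $c_l(r)$ of $\vartheta\mapsto\hat g(r\zeta_\vartheta)$. Polar coordinates give
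$$\sum_l\int\Big(|r|+\frac{l^2}{|r|}\Big)|c_l(r)|^2\,\dint r\leq C\int_{\RR^2}\big(|\hat g|^2+|\nabla\hat g|^2\big)\leq C\|g\|_{L^2}^2,$$
and $|l|\leq|r|+l^2/|r|$.

Let $\kappa$ be the periodization of $x\mapsto e^{-|x|}$ on $\TT^2$. Its Fourier coefficients are proportional to $(1+|k|^2)^{-3/2}$, so that \eqref{eq:sobolev} is a constant multiple of $\iint\kappa(x-x')\,\mu(\dint x)\cdot\mu(\dint x')$. We split
$$\kappa=\kappa_1+\kappa_2,\qquad \kappa_1(x)=(\kappa(x)-\kappa(0))\,w(|x|/h).$$

\paragraph{Step 2: The smooth part.} The function $\kappa_2$ is smooth, so that its Fourier coefficients decay faster than any power, with constants depending on $h$. Moreover, $\hat\mu(k)=n(\Sigma_b(\cM)-\Sigma_b(\tM))$ for $b(m)=\varphi(Y)e^{-{\rm i}k\cdot L(m)}$, whose $C^5$-norm is at most $C(1+|k|)^5$. The contribution of $\kappa_2$ is therefore bounded by the last term in the lemma.

\paragraph{Step 3: The singular part.} The function $\kappa_1$ is supported in $\{|x|\leq h/4\}$ and satisfies $|\nabla\kappa_1|\leq C$ and $|\nabla^2\kappa_1(x)|\leq C/|x|$, uniformly in $h$. Put $d_j=|L_j-\tilde L_j|\leq C|e_j|$ and $r_{jl}=|L_j-L_l|$. A pair $(j,l)$ with $d_l\leq d_j$ contributes a bounded multiple of
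$$\kappa_1(L_j-L_l)-\kappa_1(\tilde L_j-L_l)-\kappa_1(L_j-\tilde L_l)+\kappa_1(\tilde L_j-\tilde L_l).$$
In modulus this is always at most $Cd_j$. If $r_{jl}>4d_j$, it is at most $Cd_j^2\,r_{jl}^{-1}\,{\bf 1}\{r_{jl}\leq h\}$.

The $L_j$ form a Poisson process with density at most $Cn$. Hence, for a large constant $C_1$,
$$N_j=\sup_{r>0}\big(\#\{l:r_{jl}\leq r\}-C_1nr^2\big)$$
has a uniformly exponential tail given $L_j$, and $\EE\sum_jN_j^2\leq Cn$. By the definition of $N_j$ and an integration by parts,
$$\#\{l:r_{jl}\leq4d_j\}\leq N_j+Cnd_j^2,\qquad\sum_{l:\,4d_j<r_{jl}\leq h}r_{jl}^{-1}\leq\frac{N_j}{4d_j}+Cnh.$$
The contribution of $\kappa_1$ is thus at most $C\sum_j(N_jd_j+nd_j^3+nhd_j^2)$. We take expectations, apply the Cauchy--Schwarz inequality to the first term and divide by $n^2$. This gives the first three terms of the bound. \hfill$\Box$

\subsection{Improving the exponent}

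\begin{proposition}\label{prop:bootstrap}
The statement \textbf{\textup{(H$_{1/2}$)}} is true, and \textbf{\textup{(H$_\theta$)}} implies \textbf{\textup{(H$_{\theta'}$)}}.
\end{proposition}

\paragraph{Proof:} For the first assertion, let $\hat\xi_0$ minimize $|n\Phi(\xi)-W(\xi_0,\cM)|$ over the admissible $\xi$. By \eqref{eq:injective} we have $n|\hat\xi_0-\xi_0|\leq C|W(\xi_0,\cM)-n\Phi(\xi_0)|$, and this centred Poisson sum has $L^8$-norm at most $C\sqrt n$.

Now assume \textbf{(H$_\theta$)}. Enlarge the constant in $\BB=B(0,Kn^{1/3})$ so that the estimators of Lemma \ref{lem:local} are based on $\BB$ for all $|y|\leq2n^{1/3}$.

\paragraph{Step 1: Adding one rod.} Add an admissible mark $m_0$ with $|X_0|\leq2n^{1/3}$. Draw a replica $\tM$ of $\cM$ in $\BB$, ignoring all data that involve $m_0$. Let $\hat\xi_0$ be a measurable minimizer of $|W(\xi,\tM)-W(\xi_0,\cM)|$ over the admissible $\xi$. Since $\xi_0$ competes in this minimization,
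$$|W(\hat\xi_0,\tM)-W(\xi_0,\tM)|\leq2\,|W(\xi_0,\cM)-W(\xi_0,\tM)|.$$
We apply Lemma \ref{lem:coercive} to the Poisson process $\tM$, and then Lemma \ref{lem:contraction}. In the latter, the supremum is at most $Cn^{-2\theta'}$ by Lemma \ref{lem:local} and \eqref{eq:replica}. The cubic term is at most $Cn^{-3\theta}\leq Cn^{-2\theta'}$ by \eqref{eq:apriori}, and $[e]_{2,Q}/n\leq h[e]_{2,Q}^2+h^{-1}n^{-2}$. For all $Y_0$ and $\beta_0$ we obtain
\begin{equation}\label{eq:cavity}
\int_{|\alpha_0|\leq4a}\EE|\hat\xi_0-\xi_0|^2\,\dint\alpha_0\leq Ch\,[e]_{2,B(X_0,2)}^2+C_h\,n^{-2\theta'}.
\end{equation}

\paragraph{Step 2: Closing the inequality.} Let $M(r)=\sup_{|y|\leq r}[e]^2_{2,B(y,2)}$. Since $\xi$ has a bounded density given $U$, \eqref{eq:mecke} and \eqref{eq:cavity} yield
$$M(r)\leq Ch\,M(r+2)+C_h\,n^{-2\theta'},\qquad 0\leq r\leq n^{1/3}.$$
Fix $h$ with $Ch\leq1/2$ and iterate this inequality $\lfloor n^{1/3}/2\rfloor$ times. As $M$ is bounded by a constant, it follows that $M(0)\leq Cn^{-2\theta'}$. For $X_0=0$, the left-hand side of \eqref{eq:cavity} is therefore at most $Cn^{-2\theta'}$. By translation invariance the same is true for any $X_0$, provided that $\BB$ is centred at $X_0$.

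\paragraph{Step 3: Fixed marks and higher moments.} Let $m_0$ be deterministic with $|\alpha_0|,|\beta_0|\leq2a$. Choose $k$ uniformly in the disc of radius $a$ in $U_0^\perp$. The line of $m_0$ has the coordinates $(\alpha_0-k,\beta_0)$ with respect to $(X_0+k,U_0)$. We apply the above estimator with this new blurred rod and add $(k,0)$ to the result. By \textbf{(F2)}, the signs it needs belong to the original data. Since $\alpha_0-k$ has a bounded density, Step 2 shows that the mean square error is at most $Cn^{-2\theta'}$ for every $m_0$.

Finally, split $\cM$ at random into nine independent processes of density $n/9$. They provide nine independent estimators with this accuracy, and we take their coordinatewise median. If a coordinate of the median has error greater than $tn^{-\theta'}$, then so have at least five of the nine estimators. By Chebyshev's inequality this has probability at most $Ct^{-10}$. Hence the $L^8$-error is at most $Cn^{-\theta'}$, which is \textbf{(H$_{\theta'}$)}. \hfill$\Box$

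\subsection{Completing the proof}

Since $\frac12(6/5)^4>1$, four applications of Proposition \ref{prop:bootstrap} give \textbf{(H$_1$)}. We return to the torus, where all local estimators remain available by \textbf{(A)}. Projecting $\hat\xi_0$ onto the admissible set and averaging over the auxiliary randomness does not increase its error. The line with the resulting coordinates satisfies Theorem \ref{thm:reconstruction} (i).

For (ii), choose $R\in[n^{1/3},2n^{1/3}]$ such that $\Lambda/R$ is an integer. Let $(\psi_k)$ be a smooth partition of unity indexed by the grid of mesh $R$, such that $\psi_k$ is supported within distance $2R$ of $k$ and $|\nabla^l\psi_k|\leq CR^{-l}$ for $l\leq5$. Put $b_k(m)=\psi_k(X)\tau(u)$. The resultant of its force is
$$V_k(y)=-\iint w_0'(s)\,\psi_k(y-\alpha-sv)\,(\nabla_\beta\tau)^\sharp\,\dint s\,\pi(\dint\omega).$$
Because $\int w_0'=0$, we have $\sum_kV_k=0$ and $|\nabla^lV_k|\leq CR^{-1-l}$ for $l\leq4$. The corrected functions $b_k^*=b_k-b_{V_k}$ thus still add up to $\tau(u)$, so that
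$$S=n\sum_k\Sigma_{b_k^*}(\cM).$$
The force of $b_k^*$ has the resultant $F_k=V_k-\cK V_k$, and $|F_k|_{2,1}\leq C$ by \eqref{eq:K}. Furthermore, $|b_k^*|_{4,2}\leq CR^{3/2}$ and $|b_k^*|_{4,1}\leq CR^3$. Proposition \ref{prop:linear} with $\rho=0$ and $\varepsilon=1/n$ provides estimators $\hat\Sigma_k$ with
$$\|\hat\Sigma_k-\Sigma_{b_k^*}(\cM)\|_2\leq C\big(R^{3/2}n^{-3/2}+R^3n^{-2}+n^{-1}\big)\leq C/n.$$

We use independent auxiliary randomness for different $k$. The $k$-th error then depends only on its own randomness and on the marks within distance $CR$ of $k$. It is therefore independent of all but a bounded number of the other errors. There are at most $\Lambda^3/n$ indices, so that
$$\VV\Big(S-n\sum_k\hat\Sigma_k\Big)\leq C\Lambda^3/n.$$
After the addition of a suitable constant, $n\sum_k\hat\Sigma_k$ is an estimator of $S$ with mean square error at most $C\Lambda^3/n$. The conditional expectation $\EE[S\,|\,\cD]$ does at least as well, which proves (ii). \hfill$\Box$

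\end{document}
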